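\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{remark}[equation]{Remark}
\newenvironment{rmk}{\begin{remark}\rm}{\end{remark}}

\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\inj}{\mathrm{Inj}\,\mathrm{Rad}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\def\G{\Gamma}
\def\g{\gamma}
\def\d{\partial}

\begin{document}

\title[Wild ends of finite volume]
{Wild ends of finite volume and nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 Mathematics Subject Classification.} Primary 53C20.
{\it Keywords:} tameness, finite volume, nonpositive curvature, end.}

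\begin{abstract}
We show that a complete finite volume manifold of bounded nonpositive
sectional curvature with finitely generated fundamental group is tame if its
dimension is at most four, and give counterexamples in every higher dimension.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ stands for the sectional curvature of a smooth Riemannian
metric. A connected manifold is {\it tame\,} if it is diffeomorphic to the
interior of a compact manifold with (possibly empty) boundary. A tame manifold
has finitely generated fundamental group, and the {\it tameness problem\,} for
a class of manifolds asks whether the converse holds in that class. We solve it
for manifolds of finite volume and bounded nonpositive curvature:

\begin{thm}\label{thm: main}
\textup{(1)} If $n\le 4$, then every complete finite volume $n$-manifold with
$-1\le K\le 0$ and finitely generated fundamental group is tame.\newline
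\textup{(2)} If $n\ge 5$, then there is a complete finite volume $n$-manifold
with $-1\le K\le 0$ whose fundamental group is finitely generated but not
finitely presented. In particular, it is not tame.
\end{thm}

The best known tameness problem is Marden's conjecture for hyperbolic
$3$-manifolds, proved by Agol~\cite{Ago} and Calegari--Gabai~\cite{CG}, and
extended to pinched negative curvature by Bowditch~\cite{Bow}. There the
difficulty lies in ends of infinite volume. Once the curvature may vanish, ends
of finite volume can be wild too: Gromov~\cite{Gro} built a complete finite
volume graph manifold with $-1\le K\le 0$ out of infinitely many pieces.
Its fundamental group is infinitely generated.

On the positive side, a complete finite volume manifold with $-1\le K\le 0$ is
tame if $K<0$ or the metric is real analytic (Gromov~\cite{Gro, BGS}), if its
universal cover is a visibility manifold (Eberlein~\cite{Ebe}), or if the
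diameters of its immersed totally geodesic flat $2$-tori are bounded away from
zero (Schroeder~\cite[Appendix 2]{BGS}). In the same appendix Schroeder proved
Theorem~\ref{thm: main}(1) for $n=3$, see also~\cite[Section 2]{Bel}. As far as
we know, the problem has since remained open for every $n\ge 4$. Work on the
topology of ends, such as~\cite{ANP}, ensures tameness by excluding short
closed geodesics.

The proofs give a little more:
\begin{itemize}
\item In (1) it is enough to assume that the injectivity radius tends to zero
at infinity, see Corollary~\ref{cor: dim four}.
\item The manifold in (2) has infinite dimensional second homology with $\Z_2$
coefficients, and its volume can be made arbitrarily small, see
Theorem~\ref{thm: dim five}.
\end{itemize}

The graph manifold in~\cite{Gro} is a chain of blocks, each with a short circle
factor, and every new block brings new generators. We arrange the blocks in a
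plane instead, so that a new block is attached along two adjacent faces which
together carry its fundamental group. This is the mechanism behind the finitely
generated, infinitely presented groups of Bestvina--Brady~\cite{BB} and
Brady~\cite{Bra}. The main issue is to reconcile it with circles whose lengths
tend to zero while the curvature stays bounded and nonpositive.

We do not know whether a finitely {\it presented\,} fundamental group forces
tameness when $n\ge 5$.

Section~\ref{sec: three} produces a hyperbolic $3$-manifold from which the
blocks are made, Section~\ref{sec: metrics} modifies its metric, and
Section~\ref{sec: five} assembles the examples in (2). In
Section~\ref{sec: four} we deduce (1) from Theorem~\ref{thm: structure}, which
describes wild ends in all dimensions and is proved in
Section~\ref{sec: proof}. The last two sections are independent of the others.

\section{A hyperbolic $3$-manifold over the torus}
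\label{sec: three}

Tile the torus $T=\R^2/(2\Z)^2$, with coordinates $x_1, x_2$, by four unit
squares. For a square $\sigma$ let $\d^-\sigma$ be the union of its left and
bottom sides, and $\d^+\sigma$ the union of the other two.

\begin{thm}\label{thm: V}
There is a closed hyperbolic $3$-manifold $V$ and a smooth map $p\colon V\to T$,
transverse to the edges and vertices, such that the preimages $V_\sigma$ of the
closed cells have the following properties.\newline
\textup{(1)} The surfaces $H_j=p^{-1}\{x_j\in\Z\}$, $j=1,2$, are totally
geodesic and meet orthogonally.\newline
\textup{(2)} If $\sigma$ is an edge, then each component of $V_\sigma$ has
positive genus and maps onto $\sigma$.\newline
\textup{(3)} If $\sigma$ is a square, then $V_\sigma$ deformation retracts onto
$p^{-1}(\d^-\sigma)$, and also onto $p^{-1}(\d^+\sigma)$.
\end{thm}

The manifold $V$ will be a branched cover of a circle bundle over $T$.
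Assigning ideal octahedra to the crossings of a planar diagram, as we do below,
is a device of Costantino--Thurston~\cite{CT}.

\begin{proof}
{\it Step 1: a diagram.}
In the square $Q=[0,1]^2$ draw two horizontal and four vertical segments
joining opposite sides. They enclose a row of three rectangles; we make the
outer two tall and narrow, and the middle one wide and short. Fix a large $k$.
Inside each outer rectangle deform the two vertical segments so that they cross
each other $2k$ times, and inside the middle one do the same to the two
horizontal segments. This can be done so that the six arcs are smooth and never
have slope $\pm 1$.

Twelve complementary regions meet $\d Q$. Four of them, one for each side of
$Q$, have $2k+2$ crossings on the boundary; mark a point of $\d Q$ in each of
these four. Also mark a point in every region disjoint from $\d Q$. Across each
edge of the diagram that separates two marked regions draw a path joining their
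marked points. These paths cut $Q$ into $6k$ quadrilaterals and four pentagons.
A quadrilateral contains one crossing, and the two arcs in it join opposite
sides. A pentagon contains a corner of $Q$ and two crossings. Its sides, in
cyclic order, are $Y_0, X_0, Y_1, Y_2, X_1$, where $Y_0, X_0$ lie in $\d Q$ and
meet at the corner. One horizontal arc joins $X_0$ to $X_1$, and two disjoint
vertical arcs join $Y_0$ to $Y_1$ and to $Y_2$.

{\it Step 2: polyhedra.}
Let $R$ be one of these polygons. In the prism $R\times [0,\pi]$ draw one of
the arcs of $R$ (the horizontal one, if $R$ is a pentagon) on the bottom, and
the rest on the top. Collapse each of these arcs, and each edge over a marked
point, to an ideal vertex. The result is a right-angled hyperbolic polyhedron
of finite volume. For a quadrilateral it is the regular ideal octahedron. For a
pentagon, let $b_1, b_2$ be the bottom faces, with $b_1$ adjacent to $Y_0$, and
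let $t_1, t_2, t_3$ be the top faces, listed from $X_0$ to $X_1$. In the upper
half-space the polyhedron lies over the rectangle $[0,6]\times[0,2\sqrt3]$. The
faces $Y_1, Y_2, b_2, t_2$ are the vertical planes over its left, right, lower
and upper sides, and the other faces lie on these hemispheres:
\[
\begin{array}{c|cccccc}
 & X_0 & X_1 & Y_0 & b_1 & t_1 & t_3\\ \hline
\text{center} & (2,0) & (5,0) & (3,2\sqrt3) & (4,1/\sqrt3) & (0,\sqrt3) & (6,\sqrt3)\\
\text{radius} & 2 & 1 & 3 & 1/\sqrt3 & \sqrt3 & \sqrt3
\end{array}
\]

Doubling along the top and bottom faces gives a hyperbolic structure on
$R\times S^1$ with the arcs and the fibers over marked points removed. Over
each side of $R$ not in $\d Q$ there is a totally geodesic thrice-punctured
sphere. Glue these spheres in pairs by isometries, rotating the fiber by $0$ or
$\pi$ so that the arcs match. We get a complete finite volume hyperbolic
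manifold whose boundary lies over $\d Q$ and is totally geodesic, except for
right angles over the corners of $Q$. Reflecting in the boundary, we obtain a
complete finite volume hyperbolic manifold over $T$ made of four copies,
permuted by $\Z_2^2$. It is the complement of a link $\mathcal L$ in a circle
bundle over $T$ minus the marked points.

{\it Step 3: filling the cusps.}
In the cusps over marked points choose disjoint horotori on which the fiber has
a fixed small length. This length can be taken independent of $k$ because only
two polyhedra are used. Over a marked point of $\d Q$ the horotorus is the
double of a flat annulus made of $2k+2$ annuli whose widths are bounded below.
For large $k$ the closed geodesic orthogonal to the fibers is therefore longer
than $2\pi$, and we fill along it. Over a marked point inside $Q$ we fill along
any slope longer than $2\pi$ that meets the fiber once. Doing this
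equivariantly gives a circle bundle $E\to T$ with a $\Z_2^2$-action that
preserves $\mathcal L$ and is generated by reflections in the preimages of
$\{x_1\in\Z\}$ and $\{x_2\in\Z\}$.

By the Gromov--Thurston $2\pi$-theorem~\cite{BlH}, filling along slopes longer
than $2\pi$ on disjoint horotori yields a complete finite volume metric of
pinched negative curvature. Hence $E-\mathcal L$ is hyperbolic by Thurston's
hyperbolization theorem~\cite{Kap}. By the hyperbolic Dehn surgery theorem for
orbifolds~\cite{DM}, the orbifold $E$ with cone angle $2\pi/q$ along
$\mathcal L$ is hyperbolic for large $q$. By Selberg's lemma it has a finite
manifold cover $V$, which we take to be regular over $E/\Z_2^2$. Let $p$ be the
composite $V\to E\to T$. A smooth action of a finite group on a closed
hyperbolic $3$-manifold preserves some hyperbolic metric~\cite{DL}, and we use
such a metric for the deck group. Locally $H_1$, $H_2$ are fixed sets of
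involutions in this group, and where they meet the involutions commute. This
proves (1).

In particular, the components of $H_1\cap H_2$ are closed geodesics. By
residual finiteness we may assume, after passing to a further regular cover,
that each of them covers its fiber in $E$ at least twice. If $\sigma$ is an
edge, then a component $F$ of $V_\sigma$ is a cover of some degree $d$ of the
annulus $\sigma\times S^1$, branched to order $q$ over at least two points.
Thus $\chi(F)\le -d$, while $F$ has at most $d$ boundary circles, and (2)
follows.

Since the arcs never have slope $\pm 1$ and are orthogonal to $\d Q$, a
partition of unity gives a vector field $\xi$ on $E$ that is tangent to
$\mathcal L$, satisfies $(dx_1+dx_2)(\xi)=1$, and has $dx_j(\xi)>0$ where
$x_j\in\Z$. Its flow lifts to $V$. Every orbit that meets $V_\sigma$ enters it
over $\d^-\sigma$ and leaves it over $\d^+\sigma$, and by transversality the
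times of entry and exit are continuous. Sliding along the orbits proves (3).
\end{proof}

\section{Shrinking the corner circles}
\label{sec: metrics}

From now on $\sigma$ is a closed cell of the unit square tiling of $\R^2$, and
$V_\sigma$ is the preimage in $V$ of its image in $T$. Thus $V_\sigma$ is a
compact manifold with corners of dimension $1+\dim\sigma$, possibly
disconnected. The {\it height\,} $h(\sigma)$ is the value of $x_1+x_2$ at the
center of $\sigma$.

\begin{thm}\label{thm: metrics}
There are $C, c>0$ such that for each $w_0\ge 2$ one can attach collars to the
faces of every $V_\sigma$, and put a metric on the resulting manifold with
corners $W_\sigma$, so that the following holds.\newline
\textup{(1)} If $\rho$ is a face of $\sigma$ of codimension $d$, then $W_\rho$
is the corresponding face of $W_\sigma$, and it has a neighborhood isometric to
$W_\rho\times [0,\frac12)^d$.\newline
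\textup{(2)} $-C\le K\le 0$ on $W_\sigma$.\newline
\textup{(3)} $\Vol W_\sigma\le C(w_0+|h(\sigma)|)^{\dim\sigma}$, and if $\sigma$
is a vertex, then $\Vol W_\sigma\le Ce^{-c(w_0+|h(\sigma)|)}$.\newline
\textup{(4)} The construction is invariant under the translation by $(2,-2)$.
\end{thm}

We use two facts on warped products~\cite{BO}. If $B$ has $K\le 0$ and $\Phi>0$
is a convex function on $B$, then $g_B+\Phi^2g$ has $K\le 0$ whenever $g$ does.
If $g=d\theta^2$, then its curvature is bounded in terms of the curvature of
$B$ and $\Phi^{-1}\Hess\Phi$.

We also use the regularized maximum $m_\nu(s,t)=\frac12(s+t+\chi(s-t))$, where
$\chi$ is a smooth, even, convex function with $\chi(s)=|s|$ for $|s|\ge\nu$.
It is convex and nondecreasing in each variable, so $m_\nu(f,g)$ is convex if
$f$ and $g$ are. It lies between $\max$ and $\max+\nu$, and equals $\max$ if
$|s-t|\ge\nu$.

\begin{proof}
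Fix $r>0$ so that the $r$-neighborhoods of the circles in $H_1\cap H_2$ are
disjoint embedded tubes, each meeting $H_1\cup H_2$ only in four radial annuli.
Choose $\delta_0>0$ and $a\in(0,r)$ with
\[
3\delta_0<\sinh r-r,\qquad \sinh a-a<\delta_0 .
\]
Write $m=m_\nu$, where $\nu\le\frac16$ is small in terms of $r,\delta_0,a$.
For a square $\sigma$ and a vertex $v$ set
\[
w=w(\sigma)=w_0+\delta_0|h(\sigma)|,\qquad L=L(v)=w_0+\delta_0(|h(v)|+2).
\]
If $v$ is a vertex of $\sigma$, then $\delta:=L-w$ is one of $\delta_0$,
$2\delta_0$, $3\delta_0$. We shall attach collars of width $w$ to $V_\sigma$,
and use $\delta$ to make the metric on a face depend only on the numbers $L$ at
its ends. Fix a square $\sigma$.

{\it Step 1: deepening the corners.}
Near a corner circle over $v$ the metric on $V_\sigma$ is
\[
dt^2+\sinh^2\! t\,d\varphi^2+\cosh^2\! t\,d\theta^2,\qquad
0\le t\le r,\quad 0\le\varphi\le\pi/2 .
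\]
Let $t$ range over $[-\delta,r]$ instead, and replace $\sinh t$ by the function
$s(t)$ equal to $t+\delta$ for $t\le 0$ and to $m(t+\delta,\sinh t)$ for
$t\ge 0$. Then $s$ is smooth, convex and increasing, equals $t+\delta$ for
$t\le a$, and equals $\sinh t$ near $r$. The quadrant $B$ with the metric
$dt^2+s^2d\varphi^2$ has $K\le 0$, its part $\{t\le a\}$ is Euclidean, and
$f=\cosh t$ has positive definite Hessian on $\{t>0\}$. Until Step 3 we
disregard the coefficient of $d\theta^2$ on $\{t\le a/8\}$.

{\it Step 2: product collars.}
Let $0<\eta<\min\{1,\delta_0/3\}$ be small and put $\psi(x)=m_\eta(0,x)$. Thus
$\psi$ is convex, vanishes for $x\le-\eta$, and equals $x$ for $x\ge\eta$.
In normal coordinates along a face the metric is $dy^2+g_y$ with
$0\le y\le 2\eta$. Replace it by
\[
dx^2+g_{\psi(x)},\qquad -w\le x\le 2\eta,
\]
and extend $t$ to the new collar by the substitution $y=\psi(x)$. The collars
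of two faces overlap only where $t<0$, and there we perform both substitutions
on the Euclidean base. Hence the part $\{t\le a\}$ of $B$ becomes the Euclidean
region
\[
U=\{(x,x')\,:\ x,x'\ge -w,\ \ t\le a\},\qquad
t=\sqrt{\psi(x)^2+\psi(x')^2}-\delta .
\]

Let us check that $K\le 0$ outside $\{t\le a/8\}$. For small $\eta$ each normal
segment lies in the hyperbolic part or in a tube. In the first case the new
metric is $dx^2+\cosh^2\!\psi(x)\,g_0$ with $g_0$ hyperbolic, so $K\le 0$. In
the second case write the metric of $B$ as $dy^2+b(y,z)^2dz^2$. Since $b$ is
convex in $y$ with $b_y(0,z)=0$, the function $b(\psi(x),z)$ is convex in $x$,
so the new base has $K\le 0$. It remains to see that
$\hat f(x,z)=f(\psi(x),z)$ is convex on it. With $e=\d_z/b$ one computes
\begin{align*}
\Hess\hat f(\d_x,\d_x)&=\psi'^2\Hess f(\d_y,\d_y)+\psi''f_y,\\
\Hess\hat f(\d_x,e)&=\psi'\Hess f(\d_y,e),\\
\Hess\hat f(e,e)&=\Hess f(e,e)-(1-\psi'^2)f_y\,b_y/b .
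\end{align*}
Here $f_y\ge 0$, and $f_y$, $b_y$ are $O(\eta)$. So the value of $\Hess\hat f$
on $\alpha\d_x+\beta e$ is at least the value of $\Hess f$ on
$\alpha\psi'\d_y+\beta e$ minus $O(\eta^2)\beta^2$. This is nonnegative for
small $\eta$, as $\Hess f$ is uniformly positive on $\{t\ge a/8\}$.

{\it Step 3: the length of the circle.}
For $\kappa>0$ consider the convex function
\[
\Phi_0=\cosh(a/2)\,\exp\bigl(\kappa\, m(\,m(x,x')-\delta,\ 1-L\,)\bigr)
\]
on $U$. Where $0\le t\le a$ we have $0\le\max\{x,x'\}\le a+\delta$. So for a
small $\kappa$, independent of $w$ and $L$, in this part of $U$
\[
\cosh(a/4)+\nu<\Phi_0<\cosh(3a/4)-\nu .
\]
Let $\Phi=\Phi_0$ on $\{t<a/4\}$ and $\Phi=m(\cosh t,\Phi_0)$ on
$\{a/8<t\le a\}$. The two formulas agree on the overlap, $\Phi$ is smooth with
$\Hess\Phi\ge 0$, and $\Phi=\cosh t$ for $t\ge 3a/4$. Use $\Phi^2$ as the
coefficient of $d\theta^2$ over $U$. This defines $W_\sigma$, and $K\le 0$
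on it.

The first two derivatives of $\log\Phi_0$ are bounded independently of $w$ and
$L$. Outside $\{t<a/4\}$ the metric is locally isometric to one of finitely
many compact models, since there are four manifolds $V_\sigma$ and three values
of $\delta$, and the long collars are products. This proves (2).

To prove (1), consider the part of $U$ where $x'\le\frac12-w$, and put
$u=x-\delta$, so that $u\ge -L$. If $x\ge x'+\nu$, then $m(x,x')=x$. Otherwise
both $m(x,x')-\delta$ and $u$ are at most $1-L-\nu$. In either case
\[
\Phi_0=\cosh(a/2)\exp\bigl(\kappa\, m(u,1-L)\bigr).
\]
Moreover $t=u$ wherever one of them is positive. So $\Phi$ is a function
$\Phi_L(u)$ that depends only on $L$, and which we extend by $\cosh u$ to
$u\le r$. Therefore the metric is a product near the face over an edge $\rho$.
This face is obtained from the hyperbolic surface $V_\rho$ by replacing the
collar $[0,r]\times S^1$ of each boundary circle over an endpoint $v$ with
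\[
\bigl([-L,r]\times S^1,\ du^2+\Phi_L(u)^2d\theta^2\bigr),\qquad L=L(v).
\]
The description does not involve $\sigma$, and we take it as the definition of
$W_\rho$. For $u\le\frac12-L$ the function $\Phi_L$ equals the constant
$\cosh(a/2)e^{\kappa(1-L)}$, and we let $W_v$ be $V_v$ scaled by this constant.
Now (1) holds, and so does (3) because $\Phi$ is uniformly bounded. Finally,
the translation by $(2,-2)$ preserves $V_\sigma$ and $h(\sigma)$, which
gives (4).
\end{proof}

\section{Wild ends in dimension five}
\label{sec: five}

\begin{thm}\label{thm: dim five}
There is a connected $5$-manifold $M$ such that $\pi_1(M)$ is finitely
generated, $H_2(M;\Z_2)$ is infinite dimensional, and $M$ admits complete
metrics with $-1\le K\le 0$ and arbitrarily small volume.
\end{thm}

\begin{proof}
For $i=0,1,2$ let $s_i\colon\R\to\R$ be the continuous function with $s_i(0)=0$
that has slope $1$ on $[k,k+1]$ if $k\equiv i \pmod 3$, and is constant on the
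other unit intervals. Thus $s_i(u+3)=s_i(u)+1$. For a cell $\tau$ of $\R^2$ let
$\tau_i$ be the cell $(s_i\times s_i)(\tau)$. Exactly one $s_i$ is nonconstant
on each unit interval, so $\tau$ is identified with
$\tau_0\times\tau_1\times\tau_2$. Define the {\it block}
\[
M_\tau=W_{\tau_0}\times W_{\tau_1}\times W_{\tau_2}
\]
with the product metric. Its faces are the blocks $M_\rho$ with $\rho$ a face
of $\tau$. Squares $\tau=[k,k+1]\times[l,l+1]$ come in two types:
\begin{itemize}
\item[(I)] if $k\equiv l\pmod 3$, then one $\tau_i$ is a square and two are
vertices;
\item[(II)] otherwise two of the $\tau_i$ are edges and one is a vertex.
\end{itemize}
Glue the blocks along their common faces, and divide by the translation of
$\R^2$ by $(6,-6)$, which moves each $\tau_i$ by $(2,-2)$. Call the result
$M'$.

By Theorem~\ref{thm: metrics}(1), if $\rho$ has codimension $d$ in $\R^2$, then
near the interior of $M_\rho$ the glued space is isometric to
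$M_\rho\times(-\frac12,\frac12)^d$. So $M'$ is a smooth Riemannian
$5$-manifold with $-C\le K\le 0$. It is complete because a ball of radius
$\frac14$ meets only finitely many blocks. Up to the translation there are six
squares of each integer height, and $h(\tau_i)-h(\tau)/3$ is bounded. For every
square some $\tau_i$ is a vertex, so Theorem~\ref{thm: metrics}(3) gives
\[
\Vol M'\le C'\sum_{h\in\Z}(w_0+|h|)^2\,e^{-c(w_0+|h|/3)}
\]
with $C'$ independent of $w_0$. The sum is finite and tends to $0$ as
$w_0\to\infty$. A fixed rescaling makes $-1\le K\le 0$.

Let $\d^\pm M_\tau$ be the part of $M_\tau$ over $\d^\pm\tau$. We claim that up
to homotopy $M_\tau$ is obtained from $\d^-M_\tau$ by attaching cells of
dimension $\ge 2$. In type (I) no cells are needed, by
Theorem~\ref{thm: V}(3). In type (II) each component of the pair
$(M_\tau,\d^-M_\tau)$ is a product
\[
(F,\d^-F)\times (F',\d^-F')\times S^1,
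\]
where $F$, $F'$ are connected surfaces over edges, and $\d^-F$, $\d^-F'$ lie
over the initial points of these edges. By Theorem~\ref{thm: V}(2) the sets
$\d^-F$, $\d^-F'$ are nonempty. Hence each of the two pairs has a relative cell
structure without $0$-cells, up to homotopy, and the claim follows. The same
holds for $\d^+M_\tau$.

Let $M_k\subset M'$ be the union of the blocks over the squares with
$|h(\tau)|\le k$. Then $M_{k+1}$ is obtained from $M_k$ by attaching the blocks
of height $k+1$ along $\d^-M_\tau$, and those of height $-k-1$ along
$\d^+M_\tau$. So $M'$ is obtained from the compact polyhedron $M_0$ by
attaching cells of dimension $\ge 2$. Therefore $M'$ has finitely many
components, and each has finitely generated fundamental group.

In every block of type (II) pick a component $F\times F'\times S^1$. The
surfaces have positive genus, so there are circles $\alpha,\beta\subset\Int F$
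that cross exactly once, and similarly $\alpha',\beta'\subset\Int F'$. The tori
$\alpha\times\alpha'\times\{\mathrm{pt}\}$ and $\beta\times\beta'\times S^1$
meet transversely in one point, and tori in different blocks are disjoint. Thus
the $2$-tori are linearly independent in $H_2(M';\Z_2)$. Let $M$ be a component
of $M'$ that contains infinitely many of them.
\end{proof}

\begin{rmk}
Topologically $M$ is an infinite cyclic cover of a closed manifold, because the
gluing pattern is invariant under $(6\Z)^2$. Running the construction with
constant $w$ and $L=w+\delta_0$ puts a metric of $K\le 0$ on that closed
manifold.
\end{rmk}

\section{Tame ends in dimension four}
\label{sec: four}

In this section and the next, $M=X/\G$ is a complete $n$-manifold with
$-1\le K\le 0$, where $X$ is the universal cover. We assume $\inj\to 0$, which
means that for each $\e>0$ the injectivity radius is $\ge\e$ only on a compact
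subset of $M$. This holds if $M$ has finite volume~\cite[\S 8]{BGS}.

For $\g\in\G$ the displacement $d_\g(x)=d(x,\g x)$ is smooth and convex. A
nontrivial $\g$ is {\it axial\,} if the set $\Min(\g)$ where $d_\g$ attains its
infimum is nonempty, and {\it parabolic\,} otherwise. Nonzero powers of $\g$
have the same type as $\g$. If $A\cong\Z^j$ is generated by axial elements,
then by the Flat Torus Theorem~\cite[II.7.1]{BrH} the set
$\Min(A)=\bigcap_{\alpha\in A}\Min(\alpha)$ is nonempty and splits as
$Y\times\R^j$. The group $A$ acts trivially on $Y$ and as a lattice of
translations on $\R^j$. Its centralizer preserves the splitting and acts on
$\R^j$ by translations.

By the Margulis lemma~\cite[\S 8]{BGS} there are $\mu>0$ and $J\in\mathbb N$,
depending only on $n$, such that the group $\G_x$ generated by
$\{\g: d_\g(x)<\mu\}$ has a normal nilpotent subgroup $N_x$ of index
dividing $J$. In particular, $\g^J\in N_x$ for all $\g\in\G_x$.

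A ray $c$ is {\it normal\,} to a closed convex set $D$ if $d(c(r),D)=r$ for all
$r\ge 0$. Every point of $X-\Int D$ lies on such a ray. The next lemma collects
standard facts, cf.~\cite[\S\S 6--7]{BGS}.

\begin{lem}\label{lem: basic}
\textup{(1)} If $N\le\G$ is finitely generated and nilpotent, then every axial
element of $N$ is central and does not lie in $[N,N]$.\newline
\textup{(2)} If $A$ is as above, $A'\le A$ has finite index, and $\Min(A)$,
$\Min(A')$ have the same dimension, then they are equal.\newline
\textup{(3)} If $\g$ preserves a closed convex set $D$, then $d_\g$ is
nondecreasing along rays normal to $D$. If $\g$ preserves a smooth convex
function $u$, then $\langle\nabla d_\g,\nabla u\rangle\ge 0$.\newline
\textup{(4)} If $z_1,\dots,z_k$ are commuting parabolic elements and
$u=\sum d_{z_i}$, then $\langle\nabla d_{z_1},\nabla u\rangle>0$ everywhere.
\end{lem}

\begin{proof}
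(1) Let $\g\in N$ be axial. If $N$ is not abelian, then the subgroup generated
by $\g$ and $[N,N]$ has smaller nilpotency class, so by induction the
conjugates of $\g$ commute. They act on a common flat as translations of the
same length, so there are finitely many. Thus every $\beta\in N$ has a power
that commutes with $\g$. Since roots are unique in a torsion-free nilpotent
group, $\beta$ commutes with $\g$. Translation along the $\R$-factor of
$\Min(\g)$ is now a homomorphism $N\to\R$ that does not vanish on $\g$.

(2) Write $\Min(A')=Y\times\R^j$. Then $\Min(A)=Y^A\times\R^j$, where $Y^A$ is
the fixed set of $A$. If $Y^A$ has interior in $Y$, then $Y^A=Y$ because
geodesics do not branch.

(3) The projection to $D$ is equivariant and $1$-Lipschitz, so the convex
function $d_\g\circ c$ is minimal at $0$. By the first variation formula,
$\langle\nabla d_\g,\nabla u\rangle(x)$ is the increase of the derivative of
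$u$ along the geodesic from $x$ to $\g x$.

(4) By (3) the inner product is at least $|\nabla d_{z_1}|^2$, and a convex
function without a minimum has no critical points.
\end{proof}

The following theorem is proved in Section~\ref{sec: proof}. It says that a
wild manifold contains open product regions with tiny flat factors, along whose
boundary an additional direction collapses. For manifolds that are collapsed
everywhere, minimal sets with interior were found by Buyalo~\cite{Buy} and
Cao--Cheeger--Rong~\cite{CCR}, and recently in the noncompact case by
Qian--Zhang~\cite{QZ}.

\begin{thm}\label{thm: structure}
If $M$ is not tame, then there are $t\in(0,\mu)$, $j\ge 1$, points $x_i\in X$
and subgroups $A_i\cong\Z^j$ of $\G$ without parabolic elements, such that the
sets $P_i=\Min(A_i)$ have the following properties.\newline
\textup{(1)} $x_i\in\Int P_i$, and every $\g$ with $d_\g(x_i)<t$ has a positive
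power in $A_i$.\newline
\textup{(2)} For each $s>0$ and all large $i$, the elements of $A_i$ with
translation length $<s$ generate a subgroup of finite index.\newline
\textup{(3)} For each $s>0$ and all large $i$, every point of $\d P_i$ is moved
less than $s$ by an element of $\G$ that has no positive power in $A_i$.
\end{thm}

\begin{cor}\label{cor: dim four}
If $n\le 4$ and $\G$ is finitely generated, then $M$ is tame.
\end{cor}

\begin{proof}
Suppose not. Pick a compact connected subset of $M$ made of loops that generate
$\G$. Its preimage $Z\subset X$ is connected and $\G$-invariant. Fix $i$ so
large that $P_i$ misses $Z$, which is possible by
Theorem~\ref{thm: structure}(2), and that (2) and (3) of the theorem hold with
$s=t/J$. We drop the index $i$, write $P=Y\times\R^j$, and let $G$ be the
centralizer of $A$ in $\G$. The group $G/A$ acts properly on $Y$. Note that
\begin{equation}\label{eq: power}
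\text{if $y\in P$ and $d_\g(y)<\mu$, then $\g^J\in G$.}
\end{equation}
Indeed, $A'=A\cap N_y$ has finite index in $A$, and $\g^J$ centralizes it by
Lemma~\ref{lem: basic}(1). Since $P$ has interior, $\Min(A')=P$. So $\g^J$
preserves $P$ and translates $\R^j$. Its commutators with elements of $A$ then
fix $P$, and hence are trivial.

{\it Step 1: $G$ is finitely generated and virtually abelian.}
The nearest point projection maps $Z$ onto a connected $G$-invariant subset of
$\d P=\d Y\times\R^j$. Hence $G$ preserves a component $\Sigma$ of $\d Y$. Radial
projection from a point inside the convex set $Y$ identifies $\Sigma$ with a
connected open subset of a sphere of dimension $n-j-1\le 2$. If
$\dim\Sigma\le 1$, then $G/A$ acts properly on a point, a circle or a line, so
it is virtually cyclic.

Let $\dim\Sigma=2$. A proper action on a surface preserves a conformal
structure, and a planar Riemann surface is a domain in the Riemann sphere. By a
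theorem of Maskit~\cite{Mas} the domain can be chosen so that all its conformal
automorphisms are M\"obius transformations. Thus if $G^+\le G$ is the subgroup
preserving the orientation of $\Sigma$, then $G^+/A$ maps with finite kernel
onto a Kleinian group. For $y\in\Sigma\times\R^j$ consider the elements
$\g^{2J}$, where $d_\g(y)<\mu$ and $\g$ has no positive power in $A$. They exist
by Theorem~\ref{thm: structure}(3), lie in $G^+$ by (\ref{eq: power}), and have
infinite order in the Kleinian group. As they generate a nilpotent group, they
all have the same fixed set in the Riemann sphere, consisting of one or two
points. The condition $d_\g(y)<\mu$ is open, so this set is locally constant in
$y$, and hence constant and $G^+$-invariant. Therefore the Kleinian group is
elementary.

In all cases $G/A$ is finitely generated and virtually abelian. The preimage in
$G$ of a finite index abelian subgroup is nilpotent and has its commutators in
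$A$, so it is abelian by Lemma~\ref{lem: basic}(1).

{\it Step 2: a ray that cannot leave $P$.}
There is a nonempty closed convex $G$-invariant set $D$ with $x\notin\Int D$.
Indeed, if $G$ contains a parabolic element, then some power of it has finitely
many conjugates in $G$, and they commute. The sum $u$ of their displacements
has no critical points by Lemma~\ref{lem: basic}(4), and we take
$D=\{u\le u(x)\}$. Otherwise $G$ acts cocompactly on a flat
$D$~\cite[II.7.2]{BrH}, and $D\ne X$ because $M$ is noncompact.

Let $c$ be a ray normal to $D$ that passes through $x$, and let $y\in P$ be a
point of $c$ beyond $x$. If $d_\g(y)<t/J$, then by (\ref{eq: power}) and
Lemma~\ref{lem: basic}(3)
\begin{equation}\label{eq: monotone}
d_{\g^J}(x)\le d_{\g^J}(y)\le J\,d_\g(y)<t,
\end{equation}
so $\g$ has a positive power in $A$. By Theorem~\ref{thm: structure}(3) we get
$y\notin\d P$. Thus $c$ stays in $P$ beyond $x$. Also, (\ref{eq: monotone})
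bounds the injectivity radius along $c$ from below, so $c$ projects into a
compact subset of $M$.

Choose $r_k\to\infty$ and $\g_k\in\G$ such that the sequence $\g_kc(r_k)$ is
bounded. Each generator $\alpha$ of $A$ has constant displacement on $P$, so
$\g_k\alpha\g_k^{-1}$ takes finitely many values. Passing to a subsequence we
get $\g_1^{-1}\g_k\in G$. As $D$ is $G$-invariant, the distances
$d(c(r_k),D)=r_k$ are bounded, which is a contradiction.
\end{proof}

\begin{rmk}
The bound on the dimension is used only in Step 1, to turn $G/A$ into a
Kleinian group.
\end{rmk}

\section{Proof of Theorem~\ref{thm: structure}}
\label{sec: proof}

We use two ideas of Gromov~\cite{Gro, BGS}: Morse theory for a sum of functions
of displacements, and moving away from minimal sets. A sequence in $X$ is
{\it divergent\,} if its projection eventually leaves every compact subset
of $M$.

\begin{lem}\label{lem: morse}
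If $M$ is not tame, then there are $\e\in(0,\mu)$ and a divergent sequence
$x_i$ such that no parabolic element moves any $x_i$ less than $\e$.
\end{lem}

\begin{proof}
Let $\phi\colon(0,\infty)\to[0,\infty)$ be a smooth function that tends to
$\infty$ at $0$, has $\phi'<0$ on $(0,\mu)$, and vanishes on $[\mu,\infty)$.
The locally finite sum $f=\sum_{\g\ne 1}\phi\circ d_\g$ descends to a smooth
function on $M$, which is proper because $\inj\to 0$. Since $M$ is not tame,
$f$ has a divergent sequence of critical points. So it suffices to find $\e$
such that $x$ is not critical whenever $d_\g(x)<\e$ for a parabolic $\g$.

The group $N_x$ is torsion-free of Hirsch length $\le n$, so its nilpotency
class is $\le n$. Having index $\le J$, it is generated by words of length
$<2J$ in the generators of $\G_x$, and these words move $x$ less than
$R=2J\mu$. Put $s=2^{-n}\mu$. Take an $s/8$-net in the ball $B(x,nR)$, and
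cover $B(x,nR+1)$ by sets of diameter $\le s/2$. By volume comparison both can
be chosen of size bounded in terms of $n$. Hence there is $q=q(n)$ such that if
$qJ\e\le 1$, then two of the elements $1,\g^J,\dots,\g^{qJ}$ send each point of
the net into a common set of the cover. Fix such an $\e<\mu$. The ratio of the
two elements is a parabolic $\alpha\in N_x$ with $d_\alpha<s$ on $B(x,nR)$.

If $d_\alpha<s'$ on $B(x,R')$ and $d_\beta(x)<R$, then $d_{[\alpha,\beta]}<2s'$
on $B(x,R'-R)$. So by taking fewer than $n$ successive commutators with the
generators of $N_x$ we arrive at a nontrivial central element $z\in N_x$ with
$d_z(x)<\mu$. Either $z=\alpha$ or $z\in[N_x,N_x]$, so $z$ is parabolic by
Lemma~\ref{lem: basic}(1). It has finitely many conjugates in $\G_x$, and they
commute. The sum $u$ of their displacements is $\G_x$-invariant. By
Lemma~\ref{lem: basic}(3)--(4), at $x$ every term of
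\[
\langle\nabla f,\nabla u\rangle=
\sum_{\beta\ne 1}\phi'(d_\beta)\,\langle\nabla d_\beta,\nabla u\rangle
\]
is nonpositive, and the term with $\beta=z$ is negative.
\end{proof}

For $x\in X$, $t\in(0,\mu)$ and a positive multiple $e$ of $J$, let
\[
E(x,t,e)=\langle\,\g^e\,:\ d_\g(x)<t\,\rangle\le N_x .
\]
Call a triple $((x_i),t,e)$ {\it admissible\,} if $x_i$ is divergent and no
parabolic element moves any $x_i$ less than $t$. Then the groups
$E_i=E(x_i,t,e)$ are free abelian without parabolic elements by
Lemma~\ref{lem: basic}(1), and they are nontrivial for large $i$ because
$\inj\to 0$.

Let $A\le\G$ be finitely generated abelian without parabolic elements. By
Lemma~\ref{lem: basic}(2), among the sets $\Min(A')$ with $A'$ of finite index
in $A$ one of maximal dimension contains all the others. Denote it by
$\Par(A)$; it depends only on the commensurability class of $A$. For the
trivial group $\Min$ and $\Par$ equal $X$.

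\begin{lem}\label{lem: escape}
Let $\mathcal C$ stand for either $\Min$ or $\Par$. Suppose that $((x_i),t,e)$
is admissible and $x_i\notin\Int\mathcal C(E_i)$ for all $i$. Then there are an
admissible triple $((y_i),t/e,e^2)$ and groups $E_i'$ such that
\[
E(y_i,t/e,e^2)\le E_i'\le E_i\qquad\text{and}\qquad
\mathcal C(E_i')\ne\mathcal C(E_i).
\]
\end{lem}

\begin{proof}
Fix $i$, put $D=\mathcal C(E_i)$, and let $c$ be a ray normal to $D$ with
$c(r_0)=x_i$. For $r\ge r_0$ let $S(r)$ be the finite set of all $\g$ with
$d_\g<t$ on $c([r_0,r])$, and let $E(r)$ be generated by their $e$th powers.
Thus $E(r_0)=E_i$, and $S(r)$ is a decreasing step function that is continuous
from the right.

For large $r$ we have $\mathcal C(E(r))\ne D$. Indeed, every element of $E(r)$
then has bounded, and hence nonincreasing, displacement along $c$. So if
$\mathcal C(E(r))$ contains $c(0)$, it contains all of $c$, whereas $D$ does
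not. Let $r_1>r_0$ be the least number with $\mathcal C(E(r_1))\ne D$, and set
$y_i=c(r_1)$ and $E_i'=E(r_1)$. Let $S_i$ be the value of $S(r)$ just before
$r_1$. Its elements move $y_i$ by at most $t<\mu$, and
$D=\mathcal C(\langle\g^e:\g\in S_i\rangle)$.

Suppose $d_\beta(y_i)<t/e$. By Lemma~\ref{lem: basic}(1) applied to $N_{y_i}$,
the element $\beta^e$ commutes with $\g^e$ for each $\g\in S_i$, so it
preserves $D$. Its displacement is then nondecreasing along $c$, and less than
$t$ at $y_i$. Hence $\beta^e\in S(r_1)$. It follows that $\beta$ is not
parabolic and $\beta^{e^2}\in E_i'$.

It remains to show that $y_i$ is divergent. If not, then after passing to a
subsequence and translating by elements of $\G$ we may assume that $y_i$ is
bounded. Then there are finitely many possibilities for $S_i$, and hence for
$D$, so the distance from $y_i$ to $D$ is bounded. But $x_i$ lies on the
shortest segment from $y_i$ to $D$, which contradicts the divergence of $x_i$.
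\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: structure}]
Admissible triples exist by Lemma~\ref{lem: morse}, and each has a subsequence
along which the rank of $E_i$ and the dimension of $\Min(E_i)$ are constant.
Among triples with these two numbers constant, consider those of the least rank
$j$, and among them choose $((x_i),t,e)$ with the largest dimension. Put
$A_i=E_i$. Note that $j\ge 1$, and that in any admissible triple all but
finitely many of the groups have rank $\ge j$.

(1) The second assertion holds by definition. If $x_i\notin\Int P_i$ along a
subsequence, apply Lemma~\ref{lem: escape} with $\mathcal C=\Min$. For large
$i$ the group $E(y_i,t/e,e^2)$ has rank $j$, so $E_i'$ has finite index in
$A_i$. By Lemma~\ref{lem: basic}(2)
\[
\dim\Min(E(y_i,t/e,e^2))\ge\dim\Min(E_i')>\dim P_i,
\]
contrary to our choice. So (1) holds after discarding finitely many $i$.

(2) For $s\le t$ the triple $((x_i),s/e,e)$ is admissible. Hence for large $i$
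the subgroup $E(x_i,s/e,e)$ of $A_i$ has rank $j$, and its generators move
$x_i$ less than $s$.

(3) Otherwise for some $s\in(0,\mu)$ and along a subsequence there are points
$y_i\in\d P_i$ such that every $\g$ with $d_\g(y_i)<s$ has a positive power in
$A_i$. By (2) the injectivity radius at $y_i$ tends to zero, so the triple
$((y_i),s,J)$ is admissible. For large $i$ the abelian group $B_i=E(y_i,s,J)$
has rank $\ge j$, and its generators have positive powers in $A_i$. So it is
commensurable with $A_i$, and $\Par(B_i)=\Par(A_i)$. The latter set equals
$P_i$ because $P_i$ has interior. Thus Lemma~\ref{lem: escape} applies to
$((y_i),s,J)$ with $\mathcal C=\Par$. It gives an admissible triple whose
groups lie in subgroups $B_i'\le B_i$ with $\Par(B_i')\ne\Par(B_i)$. Such
subgroups have infinite index, and hence rank $<j$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
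Part (1) is contained in Corollary~\ref{cor: dim four}. For (2) take the
product of the manifold in Theorem~\ref{thm: dim five} with a flat torus of
dimension $n-5$. It is aspherical, so its fundamental group has infinite
dimensional second homology with $\Z_2$ coefficients, and therefore is not
finitely presented.
\end{proof}

\end{document}
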